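\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\smallskip\noindent{\it Proof: }}
\newcommand{\pff}{\hfill$\Box$\medskip}

\title{On the realization problem for the $K$-groups of algebras of operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the algebra of bounded operators on a Banach space. We show that
its $K$-groups may be any pair of abelian groups, with any prescribed class of
the identity, and that for countable groups the space may be taken separable.
We also treat the corresponding problems for the homotopy type of the linear
group and for the Schroeder--Bernstein index.
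\end{abstract}

Let $\B(X)$ be the algebra of bounded operators on a complex Banach space $X$.
The following problem is usually attributed to M.~Gromov, and its systematic
study was begun by Laustsen \cite{La1}.

\paragraph{Problem} {\em Given abelian groups $G_0$ and $G_1$, is there a Banach
space $X$ such that $K_0(\B(X))\cong G_0$ and $K_1(\B(X))\cong G_1$?}

\bigskip

Recall that $K_0(\B(X))$ is the Grothendieck group of the isomorphism classes
of complemented subspaces of the powers $X^n$. Both groups vanish for $\ell_p$.
Gowers and Maurey \cite{GM} produced torsion in $K_0$, and with it a space
isomorphic to its cube but not to its square. Laustsen realized the pairs
$(\mathbb Z^m,\mathbb Z^n)$ and computed the groups of the James spaces
\cite{La1,La2}. Zs\'ak \cite{Zs} obtained $K_0=\mathbb Q$, and Kania, Koszmider
and Laustsen \cite{KKL2} gave a criterion for $K_0=\mathbb Z$. More examples
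come from prescribed Calkin algebras. Motakis \cite{Mo} showed that every
separable $C(K)$ is a Calkin algebra; for his spaces the class of the identity
always generates an infinite cyclic summand of $K_0$. See \cite{LS} for recent
work in that direction. To our knowledge the problem has remained open even for
countable groups.

There is no difficulty in finding a Banach algebra $A$ with the required groups.
Two things are then needed: $A$ must be made a quotient of $\B(X)$, and the
kernel must have trivial $K$-theory. These demands pull in opposite directions.
The first asks for few operators, but the ideal of compact operators carries the
Fredholm index. The second is met by taking infinite sums, but these destroy the
$K$-theory of the quotient as well. We shall therefore take infinite sums only of
a part of the space which the quotient does not see.

The rigidity comes from an idea of Ferenczi, Pelczar and Rosendal \cite{FPR}. In
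their study of Rosenthal's problem on bases, they test a norm on $k$ successive
copies of a single vector, and draw an exact conclusion from the fact that one
constant of domination serves for every $k$. Over a subsymmetric basis all these
identically distributed sequences are equivalent, and only the constants tell
them apart. We use coefficients in a Banach space $E$ instead, and arrange that
the norm of $k$ copies of $e\in E$ detects which members of a given family of
subspaces contain $e$. The norm of an operator supplies the uniform constant, so
the operator must respect all the subspaces.

In this way we prove that every separable unital Banach algebra is the quotient
of some $\B(Z)$, with $Z$ separable, by the weakly compact operators, and that
this ideal has trivial $K$-theory (Proposition \ref{sep}). A transfinite version
of the test handles all unital Banach algebras (Proposition \ref{gen}), and the
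answer to the problem is therefore positive (Corollary \ref{main}). Finally we
show that the linear groups of Banach spaces have exactly the homotopy types of
the invertible groups of Banach algebras (Proposition \ref{hom}), and that the
Schroeder--Bernstein index takes every non-zero value (Proposition \ref{sb}).

\bigskip

We first name the property that we are after. Let $A$ be a unital Banach algebra,
with $\|1\|=1$. A Banach space $Z$ {\em realizes $A$ modulo} a Banach space $U$
if $U\simeq\ell_2(U)$, $Z\simeq Z\oplus U$, and there is a bounded surjective
homomorphism $\Phi:\B(Z)\to A$ whose kernel consists of the operators which
factor through $U$.

Suppose that $U\simeq\ell_2(U)$. Then $U\simeq U\oplus U$, so the operators
factoring through $U$ form an operator ideal. For any Banach space $Y$, let
$G(Y)$ be the group of invertible $g\in\B(Y)$ such that $g-I$ factors through
$U$. If $\rho_\theta$ is the rotation of $U\oplus U$ through the angle $\theta$,
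and $h,k$ are invertible operators on $U$, then
\begin{equation}\label{wh}
(h\oplus I)\rho_\theta(I\oplus k)\rho_\theta^{-1},\qquad 0\le\theta\le\pi/2,
\end{equation}
is a path from $h\oplus k$ to $hk\oplus I$, depending continuously on $h$ and
$k$. Our first lemma is a form of the infinite repetition argument of Kuiper
\cite{Ku}; compare \cite{Mi,La2}.

\begin{lem}\label{swindle} Let $U\simeq\ell_2(U)$, and let $g$ be a continuous
map from a compact metric space into $G(Y)$. Then $g\oplus I_U$ is homotopic in
$G(Y\oplus U)$ to the constant map $I$.
\end{lem}

\pf Using a fine partition of unity and a linear homotopy, we may assume that
$g(t)=I+\sum_{l\le m}\varphi_l(t)R_l$, where each $R_l$ factors through $U$.
Since $U^m\simeq U$, we have $g(t)=I+\beta(t)\alpha$, with $\alpha:Y\to U$ fixed
and $\beta(t):U\to Y$ continuous in $t$. Now
\[
\begin{pmatrix}I&\beta\\0&I\end{pmatrix}
\begin{pmatrix}g&0\\0&I\end{pmatrix}
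\begin{pmatrix}I&0\\-\alpha&I\end{pmatrix}
=
\begin{pmatrix}I&0\\-\alpha&I\end{pmatrix}
\begin{pmatrix}I&0\\0&h\end{pmatrix}
\begin{pmatrix}I&\beta\\0&I\end{pmatrix},
\]
where $h=I+\alpha\beta$. So $h$ is invertible, and shrinking the off-diagonal
entries to $0$ shows that $g\oplus I$ is homotopic to $I\oplus h$. Identify
$Y\oplus U$ with $Y\oplus(U\oplus U\oplus\cdots)_2$, and apply this with the
first copy of $U$. Two uses of (\ref{wh}), each performed in all pairs of
coordinates at once, then deform $h\oplus I\oplus I\oplus\cdots$ into
\[
h\oplus(h^{-1}\oplus h)\oplus\cdots=(h\oplus h^{-1})\oplus(h\oplus h^{-1})\oplus\cdots,
\]
and this into the identity. \pff

\begin{prop}\label{kiso} If $Z$ realizes $A$ modulo $U$, then $\Phi$ induces
isomorphisms $K_i(\B(Z))\cong K_i(A)$ for $i=0,1$, and takes $[I]$ to $[1]$.
\end{prop}

\pf Let $J=\ker\Phi$. The invertible elements of $I+M_n(J)$ form the group
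$G(Z^n)$. Hence $K_1(J)=\varinjlim\pi_0(G(Z^n))$ and, by Bott periodicity,
$K_0(J)\cong\varinjlim\pi_1(G(Z^n))$; see \cite[\S\S 8, 9]{Bl}. As
$Z\simeq U\oplus Z$, Lemma \ref{swindle} shows that every sphere in $G(Z^n)$
contracts in $G(Z^{n+1})$. So $K_0(J)=K_1(J)=0$, and the six-term exact sequence
gives the result. \pff

To produce $\Phi$ we describe $A$ by invariant subspaces. The device is classical
in algebra \cite{Br}.

\begin{lem}\label{sub} Let $Q$ be a dense subset of $A$ containing $0$ and $1$,
and let $E=A\oplus_1A$. Let $\mathcal E$ consist of $0\oplus A$ and the graphs
$\{(x,xq):x\in A\}$, $q\in Q$. The bounded operators on $E$ which leave every
member of $\mathcal E$ invariant are exactly the maps $(x,y)\mapsto(ax,ay)$,
$a\in A$.
\end{lem}

\pf These maps clearly have the property. If $S$ has it, then $0\oplus A$ and the
graphs of $0$ and $1$ show that $S=S_1\oplus S_1$. The other graphs give
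$S_1(q)=S_1(1)q$ for $q\in Q$, and hence for all $q\in A$. \pff

From now on we identify $A$, isometrically, with this algebra of operators on
$E$.

\bigskip

We now assume that $A$ is separable, and take $Q$ countable. Let $A_0$ be the
algebra generated by $Q$. Choose finite-dimensional spaces
$0=F_0\subset F_1\subset\cdots$ whose union $F$ is $A_0\oplus A_0$. Note that $F$
meets each member of $\mathcal E$ in a dense subspace. Let $(E_j)_{j\ge1}$ list
$\mathcal E$, each member being repeated infinitely often, and put $m_j=2^{4^j}$.

An {\em increment} of a sequence $x=(x(n))_{n\ge0}$ in $E$ is a difference
$\Delta=x(t)-x(s)$ with $s<t$. A finite family of increments is {\em disjoint} if
the intervals $(s,t]$ are pairwise disjoint. Put
\[
v_0(x)=\sup\Big(\sum\|\Delta\|^2\Big)^{1/2},\qquad
v_j(x)=\frac1{m_j}\sup\sum\dist(\Delta,E_j)\quad(j\ge1).
\]
The first supremum is over all disjoint families, and the second is over disjoint
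families with at most $m_j^3$ members. Thus $v_j\le m_j^{1/2}v_0$. Let
\[
\|x\|=\Big(\sum_{j\ge0}v_j(x)^2\Big)^{1/2},
\]
and let $X$ be the completion, in this norm, of the finitely supported sequences
with $x(n)\in F_n$ for all $n$. With $v_0$ alone this would be a $J$-sum in the
sense of Bellenot \cite{Be}, and the next lemma follows his description of the
bidual.

For $e\in F_p$ write $s_p(e)=e\one_{(p,\infty)}$, so that $\|s_p(e)\|\le2\|e\|$.
We shall twice use the following observation.
\begin{itemize}
\item[$(*)$] If no integer lies in the supports of more than two of the sequences
$z_k$, then each increment of $\sum z_k$ is the sum of at most four non-zero
increments of the $z_k$, all over the same interval.
\end{itemize}

\begin{lem}\label{bidual} The bidual $X^{**}$ is, with an equivalent norm, the
space of all $x\in\prod F_n$ with $\|x\|<\infty$. On its bounded sets, weak$^*$
convergence is coordinatewise convergence. The map $L(x)=\lim_nx(n)$ is a bounded
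operator from $X^{**}$ onto $E$ with kernel $X$.
\end{lem}

\pf Let $P_nx=x\one_{[0,n]}$. In a disjoint family of non-zero increments of
$P_nx$, all but at most one are the corresponding increments of $x$. The
exception has the form $-(x(s)-x(0))$. So $v_j(P_nx)\le2v_j(x)$ for all $j$, and
$(F_n)$ is a Schauder decomposition of $X$. Also
$\|x\|\le\liminf_n\|P_nx\|$.

By $(*)$, block sequences satisfy $v_0(\sum z_k)^2\le4\sum v_0(z_k)^2$. So every
$v_0$-continuous functional tends to $0$ on bounded block sequences. By the
Hahn--Banach theorem, any $f\in X^*$ is a sum $\sum_jf_j$ with $|f_j|\le c_jv_j$
and $\sum c_j^2<\infty$. It is therefore a norm limit of $v_0$-continuous
functionals. Thus the decomposition is shrinking, and the first two assertions
are the usual description of the bidual in that case (as for bases in
\cite[1.b.2]{LT}).

If $v_0(x)<\infty$, the $2$-variation of $x$ on $(n,\infty)$ tends to $0$. So
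$L(x)$ exists, and $\|L(x)\|\le\|x\|$. If $L(x)=0$, it follows that
$v_0(x-P_nx)\to0$. Then $v_j(x-P_nx)\to0$ for each $j$, and
$v_j(x-P_nx)\le3v_j(x)$, so $x\in X$ by dominated convergence. Clearly $L$
vanishes on $X$. Finally $Ls_p(e)=e$ and $F$ is dense in $E$, so $L$ is onto by
completeness. \pff

Every $T\in\B(X)$ thus induces an operator $\Phi(T)$ on $E$, by
$\Phi(T)L=LT^{**}$. This is the representation studied in \cite{GST}. It is a
bounded homomorphism, and its kernel is the ideal of weakly compact operators. We
compute its range by testing on successive copies of one vector.

\begin{lem}\label{test} The range of $\Phi$ is $A$.
\end{lem}

\pf Let $S=\Phi(T)$. Fix $j\ge1$, $e\in E_j\cap F$ and $\eps>0$, and put
$N=m_j^3$. The sequences $y_p=T^{**}s_p(e)$, defined for large $p$, tend to $0$
coordinatewise as $p\to\infty$, and each has limit $Se$. So we may choose
alternately $p_1<\dots<p_N$ and $0=q_0<q_1<\dots<q_N$ such that
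\[
\|y_{p_l}(n)\|<\eps\ \ (n\le q_{l-1}),\qquad
\|y_{p_l}(n)-Se\|<\eps\ \ (n\ge q_l).
\]
Consider
\[
x=\sum_{l=1}^N(-1)^{l+1}s_{p_l}(e)=\sum_{k=1}^{N/2}e\one_{(p_{2k-1},p_{2k}]}\in X.
\]
The increment of $Tx$ over $(q_{l-1},q_l]$ is within $2N\eps$ of $\pm Se$. Hence
\[
\|Tx\|\ge v_j(Tx)\ge m_j^2\big(\dist(Se,E_j)-2N\eps\big).
\]
On the other hand, a disjoint family of increments of $x$ has at most $N$
non-zero members, each equal to $\pm e$, and $v_j(x)=0$. Since $m_{i+1}=m_i^4$,
\[
\|x\|\le\Big(m_j^{3/2}+\sum_{1\le i<j}m_i^2+m_j^3\sum_{i>j}m_i^{-1}\Big)\|e\|
\le3m_j^{3/2}\|e\|.
\]
Letting $\eps\to0$ we get $\dist(Se,E_j)\le3m_j^{-1/2}\|T\|\,\|e\|$. The same
subspace occurs for arbitrarily large $j$, so $Se\in E_j$. By density
$SE_j\subset E_j$, and Lemma \ref{sub} gives $S\in A$.

Conversely, let $a\in A_0$ and put $r(n)=\max\{r\le n:aF_r\subset F_n\}$. This
function is non-decreasing and tends to infinity. Define $(Tx)(n)=ax(r(n))$.
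Since $aE_j\subset E_j$, we have $v_j(Tx)\le\|a\|v_j(x)$ for all $j$. So
$\|T\|\le\|a\|$. The operator $T^{**}$ is given by the same formula, whence
$\Phi(T)=a$. Every element of $A$ is the sum of an absolutely convergent series
in $A_0$, so it too lies in the range. \pff

It remains to find one separable reflexive space through which all weakly compact
operators on $X$ factor. For James spaces this approach is that of \cite{La2}.

Consider finitely non-zero families $y=(y_J)$, indexed by the finite intervals
$J=(p,q]$, where $y_J\in X$ is supported in $J$. A disjoint family of increments
of $y$ is obtained by choosing, for each $J$, a disjoint family of increments of
$y_J$. Define $v_j(y)$ and $\|y\|$ as before, and let $U_0$ be the completion.

The norm $v_0$ is that of an $\ell_2$-sum of finite-dimensional spaces. Each of
the norms $(2^{-j}v_0^2+v_j^2)^{1/2}$, $j\ge1$, is equivalent to it, and their
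squares add up to $\|\cdot\|^2$. So $U_0$ embeds in an $\ell_2$-sum of reflexive
spaces. It is therefore reflexive, and it is clearly separable.

\begin{lem}\label{fact} Every weakly compact $T\in\B(X)$ factors through $U_0$.
\end{lem}

\pf For $e\in F$ the vectors $T^{**}s_t(e)$ belong to $X$ and tend weakly to $0$
as $t\to\infty$. Start with $p_0=0$ and $p_1=1$. Given $p_k$ with $k\ge1$, apply
Mazur's theorem in $X^{\dim F_{p_k}}$ to find $p_{k+1}>p_k$ and a probability
$\lambda_k$ on $[p_k,p_{k+1})$ such that
\begin{equation}\label{mazur}
\Big\|\sum_t\lambda_k(t)T^{**}s_t(e)\Big\|\le2^{-k}\|e\|\qquad(e\in F_{p_k}).
\end{equation}
Put $J_k=(p_{k-1},p_k]$.

For finitely supported $x\in X$, let $\alpha x$ be the family whose coordinate at
$J_k$ is $d_k=(x-x(p_{k-1}))\one_{J_k}$, the other coordinates being $0$.
Consider a disjoint family of non-zero increments of $d_k$. All but at most one of
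them are increments of $x$ over disjoint subintervals of $J_k$. The exception is,
up to sign, also an increment of $x$ over a subinterval of $J_k$. Hence
$\|\alpha x\|\le2\|x\|$.

For finitely non-zero $y\in U_0$, write $y_k=y_{J_k}$ and $e_k=y_k(p_k)$, and put
\[
\beta y=\sum_kT^{**}\big(y_k+s_{p_k}(e_k)\big).
\]
As $x=\sum_k\big(d_k+s_{p_k}(d_k(p_k))\big)$, we have $\beta\alpha x=Tx$. For any
choice of $t_k\in[p_k,p_{k+1})$,
\[
\beta y=T\Big(\sum_kz_k\Big)+\sum_kT^{**}s_{t_k}(e_k),
\qquad z_k=y_k+e_k\one_{(p_k,t_k]}.
\]
The sequence $z_k$ is obtained from $y_k$ by repeating one value, so a disjoint
family of its non-zero increments is also one for $y_k$. It is supported in
$J_k\cup J_{k+1}$. So $(*)$ gives $\|\sum z_k\|\le4\|y\|$. Now average over the
$t_k$ with respect to the $\lambda_k$. By (\ref{mazur}), and since
$\|e_k\|\le\|y\|$, we get $\|\beta y\|\le(4\|T\|+1)\|y\|$. Thus $\alpha$ and
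$\beta$ extend to bounded operators with $T=\beta\alpha$. \pff

\begin{prop}\label{sep} Every separable unital Banach algebra $A$ is realized by
a separable space $Z$ modulo a reflexive space. The kernel of $\Phi$ is the ideal
of weakly compact operators on $Z$.
\end{prop}

\pf Let $U=\ell_2(U_0)$ and $Z=X\oplus U$. As $U$ is reflexive,
$Z^{**}/Z=X^{**}/X\simeq E$. An operator on $Z$ induces on $E$ the same operator
as its compression to $X$. By Lemma \ref{test} we get a homomorphism of $\B(Z)$
onto $A$ whose kernel is the ideal of weakly compact operators. These factor
through $U$: for the compression to $X$ this is Lemma \ref{fact}, and for the
other three matrix entries it is obvious. Conversely, an operator which factors
through $U$ is weakly compact. \pff

\paragraph{Remark} The terms $v_j$ with $j\ge1$ cannot be left out. With $v_0$
alone, the norm of $k$ copies of $e$ depends only on $k$ and $\|e\|$. The second
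half of the proof of Lemma \ref{test} would then lift every operator on $E$ which
leaves $F$ invariant.

\bigskip

We now drop the separability assumption. Sequences are replaced by functions on a
regular cardinal, and subsequences by closed unbounded sets, or {\em clubs}. The
scalar prototype of Lemma \ref{club} is the character of Loy and Willis on
$\B(C[0,\omega_1])$; see \cite{LW,KKL1}. The use of disjoint stationary sets to
produce rigid systems goes back to Shelah \cite{Sh}. The set theory we need is in
\cite[Chapter 8]{Je}.

Write $\mathcal E=\{E_i:i\in I\}$. Take an infinite cardinal
$\lambda\ge|E|+|I|$ with $\lambda^{\aleph_0}=\lambda$, and put
$\kappa=\lambda^+$. Choose pairwise disjoint stationary sets
$\Sigma_i\subset\kappa$, $i\in I$, consisting of ordinals of cofinality $\omega$.
Call a limit ordinal $\delta<\kappa$ {\em large} if its cofinality is
uncountable. Since $\kappa>\omega_1$, the large ordinals form a stationary set.

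Let $X$ now denote the space, with the supremum norm, of bounded functions
$x:[0,\kappa)\to E$ which vanish on a final segment and satisfy two conditions:
\begin{itemize}
\item if $\delta\in\Sigma_i$, then $\dist(x(\gamma)-x(\delta),E_i)\to0$ as
$\gamma\uparrow\delta$;
\item $x$ is continuous at every other ordinal.
\end{itemize}
If $\delta$ is large, each $x\in X$ is constant on some interval
$(\beta,\delta]$.

Multiplication by $\one_{[0,\beta]}$ is a contractive projection $R_\beta$ on
$X$, and $|R_\beta X|\le\lambda$. This follows by induction on $\beta$. Indeed,
$R_\beta x$ is determined by $x(\beta)$ and countably many of the $R_\gamma x$
with $\gamma<\beta$, and $\lambda^{\aleph_0}=\lambda$.

For a club $D$ let
\[
X_D=\{x\in X:\ x(\delta)=0\text{ for all large }\delta\in D\}.
\]
Let $U_0$ be the $\ell_2$-sum of all the spaces $X_D$. Take a set $\Gamma$ of
cardinality greater than $\mu=|X|+|U_0|$, and put
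\[
U=\ell_2(\Gamma,U_0),\qquad Z=X\oplus_2U.
\]
We write elements of $Z$ as $u=(u_\iota)$, where $u_0\in X$ and
$u_\iota\in X_{D_\iota}$ for $\iota\ne0$.

\begin{lem}\label{club} For every bounded operator $T:Z\to X$ there are
$S\in\B(E)$, with $\|S\|\le\|T\|$, and a club $D$ such that
\[
(Tu)(\delta)=Su_0(\delta)\qquad\text{for all $u\in Z$ and all large $\delta\in D$.}
\]
\end{lem}

\pf For a set $\Lambda$ of indices, let $R_{\Lambda,\beta}u$ have the coordinates
$R_\beta u_\iota$ for $\iota\in\Lambda$, and $0$ elsewhere. We claim that for each
$\gamma<\kappa$ there are $\Lambda_\gamma$, of cardinality at most $\lambda$, and
$\beta_\gamma<\kappa$ such that
\begin{equation}\label{dep}
(Tu)(\gamma)=(TR_{\Lambda_\gamma,\beta_\gamma}u)(\gamma)\qquad(u\in Z).
\end{equation}
Each $u$ has only countably many non-zero coordinates, all of bounded support.
So if the claim failed, we could choose recursively $\kappa$ unit vectors $u$
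with $(Tu)(\gamma)\ne0$, disjointly supported as functions of the index and the
ordinal. As $|E|<\kappa$, infinitely many of them would give the same value
$(Tu)(\gamma)$. This is impossible, since a sum of $n$ of them has norm at most
$\sqrt n$.

We may assume that the sets $\Lambda_\gamma$ increase with $\gamma$ and contain
$0$. The range of $R_{\Lambda_\gamma,\gamma}$ has cardinality at most $\lambda$.
So $T$ maps it into $R_{f(\gamma)}X$ for some $f(\gamma)$ with
$\beta_\gamma<f(\gamma)<\kappa$. Let $D$ be the set of limit ordinals $\delta$
such that, for all $\gamma<\delta$,
\[
f(\gamma)<\delta\qquad\text{and}\qquad
\delta\in D_\iota\ \text{ for all }\iota\in\Lambda_\gamma\setminus\{0\}.
\]
This is a club, since clubs are closed under intersections of fewer than $\kappa$
sets and under diagonal intersections.

Let $\delta\in D$ be large, and suppose that $u_0(\delta)=0$. Put
$\Lambda=\bigcup_{\gamma<\delta}\Lambda_\gamma$ and $u'=R_{\Lambda,\delta}u$. By
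(\ref{dep}), $Tu$ and $Tu'$ agree below $\delta$, and hence at $\delta$. Every
coordinate of $u'$ vanishes at $\delta$, so it vanishes on an interval ending at
$\delta$. Only countably many coordinates are non-zero and $\delta$ is large, so
$u'$ lies in the range of $R_{\Lambda_\gamma,\gamma}$ for some $\gamma<\delta$.
Thus $(Tu)(\delta)=0$. It follows that for all $u\in Z$,
\[
(Tu)(\delta)=S_\delta u_0(\delta),\qquad\text{where}\quad
S_\delta e=T(e\one_{[0,\delta]})(\delta),
\]
and $e\one_{[0,\delta]}$ is placed in the coordinate $0$.

Fix $e\in E$ and put $z(\gamma)=T(e\one_{[0,\beta_\gamma]})(\gamma)$. For large
$\delta\in D$, the function $z$ agrees with $T(e\one_{[0,\delta]})$ below
$\delta$. So it equals $S_\delta e$ on an interval $(g(\delta),\delta)$ with
$g(\delta)<\delta$. By Fodor's lemma $g$ is constant on an unbounded set. Hence
$z$ is eventually constant, and so is $S_\delta e$. Since $|E|<\kappa$, deleting
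an initial segment of $D$ makes $S_\delta$ independent of $\delta$. \pff

\begin{prop}\label{gen} For every unital Banach algebra $A$, the space $Z$ above
realizes $A$ modulo $U$. Moreover there is a contractive unital homomorphism
$\sigma:A\to\B(Z)$ with $\Phi\sigma=\mathrm{id}_A$.
\end{prop}

\pf Let $P$ be the projection of $Z$ onto $X$. For $T\in\B(Z)$, let $\Phi(T)$ be
the operator $S$ which Lemma \ref{club} gives for $PT$. Any finitely many clubs
have a large ordinal in common. So $\Phi$ is well defined, and it is a
contractive unital homomorphism into $\B(E)$.

Let $S=\Phi(T)$, with club $D$, and let $e\in E_i$. The limits of large ordinals
of $D$ form a club, which meets $\Sigma_i$. So some $\delta\in\Sigma_i$ is the
supremum of large ordinals $\delta_1<\delta_2<\cdots$ in $D$. Once more we test on
successive copies of $e$, this time infinitely many:
\[
x=\sum_{k=1}^\infty e\one_{(\delta_{2k-1},\delta_{2k}]}\qquad\text{(pointwise sum).}
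\]
This function takes its values in $E_i$ and is continuous except possibly at
$\delta$, so it belongs to $X$. The values $(PTx)(\delta_n)$ alternate between $0$
and $Se$, and they must converge modulo $E_i$. Hence $Se\in E_i$, and $S\in A$ by
Lemma \ref{sub}.

Conversely, $a\in A$ acts pointwise on $X$ and on each $X_D$. This defines
$\sigma(a)$, and $\Phi(\sigma(a))=a$.

If $\Phi(T)=0$, then $PT$ takes its values in some $X_D$, which is isomorphic to a
complemented subspace of $U$. So $T=PT+(I-P)T$ factors through $U$. Conversely,
an operator which factors through $U$ has the form $T_1(I-P)T_2$ with
$T_1,T_2\in\B(Z)$, and $\Phi(I-P)=0$. \pff

\begin{cor}\label{main} Let $G_0$ and $G_1$ be abelian groups, and let $g\in G_0$.
There is a Banach space $Z$ such that
\[
\big(K_0(\B(Z)),\,[I],\,K_1(\B(Z))\big)\cong(G_0,\,g,\,G_1).
\]
If the groups are countable, $Z$ may be taken separable.
\end{cor}

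\pf By Propositions \ref{kiso}, \ref{sep} and \ref{gen}, it is enough to find a
unital $C^*$-algebra with these invariants, separable in the countable case. This
is standard, and we recall a construction which works in all cardinalities.

Write $G_0$ as the cokernel of an injective map
$\mathbb Z^{(M)}\to\mathbb Z^{(N)}$, with $M\neq\emptyset$ and with matrix
$(n_{ij})_{i\in M,\,j\in N}$. Let $C$ be the algebra of continuous functions on
the circle which vanish at $1$, so that $K_0(C)=0$ and $K_1(C)=\mathbb Z$. Define
\[
\psi:c_0(M,C)\to c_0\big(N,\,C\otimes\K(\ell_2(M))\big)
\]
by letting the $j$-th coordinate of $\psi((f_i))$ be the diagonal matrix with
entries $f_i(z^{n_{ij}})$. On $K_1$ this induces the given map. So the mapping
cone of $\psi$ has $K$-groups $(G_0,0)$ \cite[15.3]{Bl}. Do the same for $G_1$,
suspend, and take the direct sum. This gives a $C^*$-algebra $B$ with $K$-groups
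$(G_0,G_1)$.

The Cuntz algebra $\mathcal O_2\subset\B(\ell_2)$ has trivial $K$-theory
\cite{Cu}. Hence the unital algebra
\[
A_1=B\otimes\K(\ell_2)+1\otimes\mathcal O_2,
\]
where $1$ is a unit adjoined to $B$, has $K$-groups $(G_0,G_1)$, and $[1]=0$ in
$K_0(A_1)$. So $g=[p]$ for a projection $p$ in a matrix algebra over $A_1$. The
projection $q=p\oplus1\in M_n(A_1)$ is full, and the corner $qM_n(A_1)q$ has the
required invariants. For countable groups all the index sets may be taken
countable, and the algebra is then separable. \pff

\bigskip

The $K$-groups of $\B(X)$ are the stable homotopy groups of the linear groups
$GL(X^n)$. One may ask instead for the homotopy type of $GL(X)$ itself. This
group is contractible for Hilbert space \cite{Ku} and for many classical spaces,
but not for all Banach spaces; we refer to Mityagin's survey \cite{Mi}. It is of
course the invertible group of a Banach algebra, and we now show that there is no
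other restriction.

\begin{prop}\label{hom} For the space $Z$ of Proposition \ref{gen}, the map $\Phi$
is a homotopy equivalence from $GL(Z)$ to the group $A^\times$ of invertible
elements of $A$.
\end{prop}

\pf The map $T\mapsto\big(T\sigma(\Phi(T))^{-1},\Phi(T)\big)$ is a homeomorphism
of $GL(Z)$ onto $G(Z)\times A^\times$. The group $G(Z)$ is a translate of an open
subset of the Banach space $\ker\Phi$, so it is contractible as soon as its
homotopy groups vanish \cite{Pa}. Let then $g$ be a continuous map from a sphere
into $G(Z)$.

Regard $Z$ as the $\ell_2$-sum of $X$ and of $|\Gamma|$ copies of $U_0$. Let $W$
be one of these summands, with projection $P_W$, and let $T\in\B(Z)$. As
$|W|\le\mu$, the set $T(W)$ is supported on at most $\mu$ summands. Also $P_WT$
vanishes on all but at most $\mu$ summands. Otherwise infinitely many unit vectors
from different summands would have the same non-zero image, which is impossible in
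an $\ell_2$-sum.

Apply this to a countable dense set of values of $g$. The summands then split into
classes of cardinality at most $\mu$, with respect to which every $g(t)$ is
diagonal. Since $|\Gamma|>\mu$, we can gather these classes into three groups of
$|\Gamma|$ summands each, the first containing $X$. Thus
$g=g_1\oplus g_2\oplus g_3$ on $(X\oplus U)\oplus U\oplus U$, and $g_1-I$ factors
through $U$. By (\ref{wh}), $g$ is homotopic in $G(Z)$ to
$(g_1\oplus g_2g_3)\oplus I_U$, and this contracts by Lemma \ref{swindle}. \pff

For example, taking $A=M_n(\mathbb C)$ gives an infinite-dimensional space whose
linear group has the homotopy type of the unitary group of $\mathbb C^n$.

\bigskip

We end with a counting problem. The {\em Schroeder--Bernstein index} of $X$ is the
number of isomorphism classes of spaces $Y$ such that each of $X$ and $Y$ is
isomorphic to a complemented subspace of the other; see \cite{Ca,FG}. Ferenczi and
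Galego \cite{FG} constructed a separable space whose index is the continuum.

\paragraph{Problem} {\em Which cardinals are Schroeder--Bernstein indices? In
particular, can the index be finite and greater than $1$?}

\begin{prop}\label{sb} Every non-zero cardinal is the Schroeder--Bernstein index
of a Banach space. If the cardinal is at most $\aleph_0$, the space may be taken
separable.
\end{prop}

\pf Take an abelian group $G_0$ of that cardinality and $G_1=0$. Let $Z$ realize,
modulo $U$, the algebra $A_1$ from the proof of Corollary \ref{main}.

We first check that $Z\simeq Z^2$. Lifting the generators of $\mathcal O_2$ and
their adjoints gives $S:Z^2\to Z$ and $T:Z\to Z^2$ such that $I-ST$ and $I-TS$
factor through $U$. Write $I-TS=\beta\alpha$ for such a factorization. The map
$(S,\alpha):Z^2\to Z\oplus U$ has the left inverse $(T,\beta)$, so
$Z\oplus U\simeq Z^2\oplus R$ for some $R$. The projection
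$I-(S,\alpha)(T,\beta)$ onto $R$ factors through $U$, so $R$ is isomorphic to a
complemented subspace of $U$. Pe{\l}czy\'nski's decomposition method gives
$R\oplus U\simeq U$, and therefore
\[
Z\simeq Z\oplus U\oplus U\simeq Z^2\oplus R\oplus U\simeq Z^2\oplus U\simeq Z^2.
\]

Now let $Y$ and $Y'$ be among the spaces counted by the index. Each contains a
complemented copy of $Z\simeq Z^2$, so each absorbs $Z^n$ for all $n$. Their
classes in $K_0(\B(Z))$ are equal if and only if
$Y\oplus Z^n\simeq Y'\oplus Z^n$ for some $n$, that is, if and only if
$Y\simeq Y'$. Since $[Z]=0$, every element of $K_0(\B(Z))$ has the form
$[W]=[W\oplus Z]$ with $W$ complemented in a power of $Z$, and $W\oplus Z$ is one
of the spaces counted. So the index is $|K_0(\B(Z))|=|G_0|$. \pff

\paragraph{Remark} None of the spaces $Z$ constructed here is reflexive. We do not
know whether Corollary \ref{main} holds within the class of reflexive spaces, nor
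whether the space in Proposition \ref{hom} may be taken separable when $A$ is
separable.

\end{document}
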